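\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Free}{\mathbf{F}}
\newcommand{\Ztwo}{\mathbb{Z}_2}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\oG}{\overline{G}}

\begin{document}
\title{Spectral radii, entropies and growth rates of quotient groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

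\keywords{Spectral radius, moment sequence, entrywise product, cogrowth,
asymptotic entropy, growth rate, right-angled Artin group}
\subjclass[2020]{20F69 (primary); 60B15, 43A35, 20F36 (secondary)}

\begin{abstract}
We determine the values taken by the spectral radius, the asymptotic
entropy, the exponential growth rate and the isoperimetric constant on
the quotients of a free group. In each case, every number between the
value for the trivial group and the value for the free group occurs. In
particular, every number in $(0,1]$ is the spectral radius of a Cayley
graph, and every real number not less than $1$ is the growth rate of a
finitely generated group. The same intermediate value theorem holds for
all finitely generated groups which virtually embed in a right-angled
Artin group. The main device is to multiply the Markov operator entrywise
by a positive definite kernel, and to compare the resulting moment
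sequences term by term.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Several classical invariants measure the size of a finitely generated
group by a single real number. The growth rate counts the elements of a
large ball. Kesten's spectral radius \cite{Kesten} records how unlikely a
random walk is to return, and is equivalent to Grigorchuk's cogrowth
\cite{Gri80}. The asymptotic entropy \cite{KV} records how fast the walk
spreads. All three are monotone under passage to a quotient, so for a
group with $m$ generators they lie between their values for the trivial
group and for the free group $F_m$. Which numbers in between occur?
Questions of this kind go back at least to Grigorchuk and de la Harpe
\cite{GH97,GH01}. There is no evident continuity argument: the space of
marked groups is totally disconnected, and the three invariants are
discontinuous on it.

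The closest earlier results concern cardinality. Erschler \cite{Erschler}
obtained continuum many growth rates, Tamuz and Zheng \cite{TZ} obtained
continuum many entropies, and Kassabov and Pak \cite{KP} obtained
continuum many values for several monotone parameters, the spectral
radius among them. More is known if the subgroup by which one divides
need not be normal. The growth rates of subgroups of $F_m$ are studied in
\cite{LWY,CLWY}, and Bowen \cite{Bowen} realized every intermediate
entropy by means of invariant random subgroups. For normal subgroups, we
know of no earlier proof that any of the three sets of values contains an
interval.

We prove that each of these sets is the whole of the admissible interval,
for every $m \geq 2$, and that the same holds for the isoperimetric
constant. The free group may be replaced by any finitely generated group
which virtually embeds in a right-angled Artin group, and the simple
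random walk by any symmetric walk with finite generating support.

Part of our argument resembles the approach of Belton, Guillot, Khare and Putinar
\cite{BGKP} to transforms of moment sequences. They operate on the
moments of a measure entry by entry, retain positivity through the Schur
product theorem, and recover the support from bounds on the new moments.
They also show that test objects built from two or three atoms suffice.
In our setting, return
probabilities form a moment sequence, and the spectral radius is the
edge of its support. We multiply the Markov operator entrywise by a
kernel derived from a product of two-point measures. This changes the
spectral radius very little, yet it hides a chosen family of relations
from every moment. We can therefore pass from a free group to an amenable
one in arbitrarily small steps.

Our ingredients have the following origins. Localization of
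operator norms by property~A is a known principle \cite{Sako}. The finite
groups which carry our kernel are those behind the homology covers of
Arzhantseva, Guentner and \v{S}pakula \cite{AGS}. Recording a path in a
right-angled Artin group follows Haglund and Wise \cite{HW}, and
Proposition~\ref{Papprox} is related to the strong convergence results of
\cite{LM,MT}. For entropy and growth, the small steps come from a
different source: Grigorchuk's recursion \cite{Gri84}, used to produce
small growth rates in \cite{GH01}, and the inverted orbits of Bartholdi
and Erschler \cite{BE}. We combine these with a Magnus embedding, in the
spirit of \cite{AGG}.

\subsection{Summary of main results}

Table~\ref{Tvalues} gives the outcome for groups with $m \geq 2$ marked
generators and the simple random walk.

{\renewcommand{\arraystretch}{1.35}
\begin{table}[h]
\begin{tabular}{|c|c|c|}
\hline
Invariant & Set of values & Result \\ \hline \hline
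Spectral radius & $[\sqrt{2m-1}/m, \, 1]$ & Corollary~\ref{Cfree} \\ \hline
Cogrowth rate ($N \neq 1$) & $(\sqrt{2m-1}, \, 2m-1]$ &
Corollary~\ref{Cfree} \\ \hline
Entropy & $[0, \, \frac{m-1}{m} \log(2m-1)]$ & Corollary~\ref{Cfree} \\ \hline
Growth rate & $[1, \, 2m-1]$ & Corollary~\ref{Cfree} \\ \hline
Isoperimetric constant & $[0, \, \frac{m-1}{m}]$ & Theorem~\ref{Tiso} \\ \hline
\end{tabular}\vspace*{2mm}
\caption{The quotients $F_m/N$ of a free group.}\label{Tvalues}
\end{table}}

\subsection{List of symbols}

\begin{itemize}
\item $\mu$ is a symmetric probability measure whose support is finite
and generates the group $G$, and $S := \supp \mu \cup \{1\}$. The same
letters denote their images in quotients of $G$.

\item $\rho$, $h$ and $v$ are the spectral radius, the entropy and the
logarithm of the growth rate. We put $\kappa := -\log \rho$, and $\beta$
stands for any one of $\kappa$, $h$ and $v$.

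\item $\Ent$ is Shannon entropy, $[n] := \{1, \ldots, n\}$, and
$\Sigma_n$ is the symmetric group on $[n]$.

\item $\Free(\Omega)$ is the free group on a set $\Omega$, and
$M^{(\Omega)}$ is the group of finitely supported functions
$\Omega \to M$. The group of order two is $\Ztwo$.

\item $\cS$ and $\cV$ are the classes of groups in
Definition~\ref{Dclasses}.
\end{itemize}

\subsection{Organization}

Section~\ref{Sprelim} collects background and proves the entrywise
comparison lemma. Section~\ref{Smain} states the main results and derives
them from an approximate version. Section~\ref{Sreduce} reduces that
version to a problem about one free group, which is solved in
Section~\ref{Sradius} for the spectral radius and in
Section~\ref{Sgrowth} for entropy and growth. Section~\ref{Siso} treats
isoperimetric constants. The appendix contains two lemmas used in
Section~\ref{Sgrowth}.

\section{Preliminaries}\label{Sprelim}

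\subsection{Moment sequences of random walks}

Let $\theta$ be a symmetric, finitely supported probability measure on a
group $G$. The Markov operator $Tf(x) := \sum_s \theta(s) f(xs)$ is a
self-adjoint contraction on $\ell^2(G)$. The return probabilities
$\theta^{*k}(1)$ are the moments of its spectral measure at $\delta_1$.
We set
\begin{gather*}
\rho(G,\theta) := \|T\| = \sup_{k \geq 1} \theta^{*2k}(1)^{1/2k}, \\
h(G,\theta) := \inf_{k \geq 1} \frac{\Ent(\theta^{*k})}{k}
\qquad \text{and} \qquad
v(G) := \inf_{k \geq 1} \frac{\log |S^k|}{k},
\end{gather*}
and omit $\theta$ when it equals $\mu$. The supremum and both infima are
also limits \cite{Kesten,KV}. Each of $\kappa$, $h$ and $v$ vanishes for
the trivial group.

\begin{lemma}\label{Llimit}
If $N_1 \leq N_2 \leq \cdots$ are normal subgroups of $G$ with union $N$,
then $\beta(G/N_j)$ is non-increasing and converges to $\beta(G/N)$.
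\end{lemma}

\begin{proof}
The definitions express $\beta$ as $\inf_k \beta_k$, where $\beta_k$ does
not increase under quotients and $\beta_k(G/N)$ depends only on
$N \cap S^{2k}$. Hence
$\inf_j \inf_k \beta_k(G/N_j) = \inf_k \beta_k(G/N)$.
\end{proof}

We use the following standard facts, in which $\oG$ is a quotient of $G$.
\begin{enumerate}
\item[(F1)] If the kernel of $G \to \oG$ is amenable, then
$\rho(G) = \rho(\oG)$ \cite{Kesten}.

\item[(F2)] If, for every $k$, each fibre of $G \to \oG$ meets $S^k$ in
at most $Ce^{\epsilon k}$ points, then $h(G) \leq h(\oG) + \epsilon$ and
$v(G) \leq v(\oG) + \epsilon$.

\item[(F3)] By Jensen's inequality, $\Ent(\nu) \geq -2 \log \|\nu\|_2$
for every probability measure $\nu$. In particular,
$h(G,\theta) \geq -2 \log \rho(G,\theta)$.

\item[(F4)] If $\alpha < h(G)$, then the set
$\{ g : \mu^{*q}(g) \leq e^{-q\alpha} \}$ has $\mu^{*q}$-measure tending
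to $1$ as $q \to \infty$ \cite{KV}.
\end{enumerate}

\subsection{Right-angled Artin groups and wreath products}

The \emph{right-angled Artin group} of a finite graph has one generator
for each vertex, and its defining relations say that adjacent generators
commute. We refer to \cite{Charney} for background. Any set of generators
generates a retract, which is the right-angled Artin group of the induced
subgraph. A non-empty word representing the identity contains a subword
$x^{\pm1} u x^{\mp1}$ in which every letter of $u$ is equal or adjacent
to the generator $x$. These groups are linear over $\mathbb{Z}$.

\begin{definition}\label{Dclasses}
A group belongs to $\cS$ if it has a subgroup of finite index which
embeds in a right-angled Artin group. It belongs to $\cV$ if it has a
subgroup of finite index which embeds in a finite direct product of free
groups of finite rank.
\end{definition}

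Thus $\cV \subset \cS$, and both classes are closed under subgroups,
finite direct products and overgroups of finite index. The class $\cS$
contains free groups, surface groups and the fundamental groups of closed
hyperbolic $3$-manifolds \cite{HW,Agol}. Groups in $\cS$ are linear over
$\mathbb{Z}$, hence residually finite.

\begin{theorem}\label{Tknown}
Let $B \in \cS$ and let $S' \subset B$ be a finite symmetric set
containing $1$.
\begin{enumerate}
\item \textup{(Property A \cite{GHW}.)} For every $c < 1$ there are a
finite set $Y \subset B$ and non-negative unit vectors
$\xi_x \in \ell^2(B)$, for $x \in B$, such that $\xi_x(b) = 0$ unless
$bx \in Y$, and $\langle \xi_x, \xi_{xs} \rangle \geq c$ for all
$x \in B$ and $s \in S'$.

\item \textup{(Rapid decay \cite{CR,Jolissaint}.)} There is a constant
$C$ such that convolution by a function $f$ supported in $(S')^q$ has
norm at most $C(1+q)^C \|f\|_2$ on $\ell^2(B)$.
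\end{enumerate}
\end{theorem}

The wreath product $L \wr \Sigma_n := L^n \rtimes \Sigma_n$ has the
multiplication
$(x;\sigma)(y;\tau) = ((x_i y_{\sigma^{-1}i})_i ; \sigma\tau)$. We call
the $x_i$ the \emph{coordinates} of $(x;\sigma)$. If $L$ acts on
$\Omega$, then $L \wr \Sigma_n$ acts on $[n] \times \Omega$ by
$(x;\sigma)(i,\omega) := (\sigma i, x_{\sigma i} \omega)$. If $G_0$ is
normal of index $n$ in $G$, with transversal $t_1, \ldots, t_n$, then the
equations $g t_i = t_{\sigma i} g_{\sigma i}$ define an embedding
\begin{equation}\label{Eembed}
G \hookrightarrow G_0 \wr \Sigma_n,
\end{equation}
under which $g \in G_0$ has trivial permutation and coordinates
$t_i^{-1} g t_i$.

\subsection{Entrywise localization}

Fix a symmetric, finitely supported probability measure $\theta$ on $G$
and a homomorphism $\pi : G \to B$.

\begin{definition}\label{Dlocal}
A finite set $Y \subset B$ is \emph{$c$-localizing} if there are vectors
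$\xi_x$ as in Theorem~\ref{Tknown}(1), with
$S' = \pi(\supp \theta) \cup \{1\}$. We write $K(Y)$ for the set of
labels of closed paths in $Y$. These are the products
$s_1 \cdots s_k \in \ker \pi$, with all $s_j \in \supp \theta$, for which
some $y \in Y$ satisfies $y \pi(s_1 \cdots s_j) \in Y$ for every $j$.
\end{definition}

\begin{lemma}\label{Llocal}
Let $N_1 \leq N_2 \leq \ker \pi$ be normal subgroups of $G$. If $Y$ is
$c$-localizing and $K(Y) \cap N_2 \subset N_1$, then
\[
c \, \rho(G/N_2, \theta) \leq \rho(G/N_1, \theta).
\]
\end{lemma}

\begin{proof}
Let $T_j$ be the Markov operator on $G/N_j$, and $\rho_j$ its norm. For
$b \in B$, let $T_{j,b}$ be the compression of $T_j$ to
$\{ x : b\pi(x) \in Y \}$. The moment $T_{j,b}^k(x,x)$ is the total
weight of the closed paths of length $k$ in $Y$, based at $b\pi(x)$,
whose label lies in $N_j$. The hypothesis therefore gives
\[
0 \leq T_{2,b}^k(x,x) = T_{1,b}^k(x,x) \leq \rho_1^k
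\qquad \text{for all } k \geq 0.
\]
So the spectral measure of $T_{2,b}$ at every basis vector is supported
in $[-\rho_1, \rho_1]$, and $\|T_{2,b}\| \leq \rho_1$.

We now multiply $T_2$ entrywise by the positive definite kernel
$\langle \xi_{\pi(x)}, \xi_{\pi(y)} \rangle$. Given a non-negative unit
vector $f \in \ell^2(G/N_2)$, put $f_b(x) := \xi_{\pi(x)}(b) f(x)$. Then
$\sum_b \|f_b\|^2 = 1$, and
\[
c \langle T_2 f, f \rangle \leq
\sum_{x,s} \theta(s) \langle \xi_{\pi(x)}, \xi_{\pi(xs)} \rangle f(x) f(xs)
= \sum_b \langle T_{2,b} f_b, f_b \rangle \leq \rho_1.
\]
Since $T_2$ is symmetric with non-negative entries, the supremum of
$\langle T_2 f, f \rangle$ over such $f$ is $\rho_2$.
\end{proof}

\section{Main results}\label{Smain}

\begin{theorem}\label{Tmain}
Let $G \in \cS$ be finitely generated, let $\beta$ be one of $\kappa$,
$h$ and $v$, and let $0 \leq \alpha \leq \beta(G)$. Then $G$ has a normal
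subgroup $N$ such that $\beta(G/N) = \alpha$. Moreover, $N$ may be chosen
to avoid any given finite subset of $G \setminus \{1\}$.
\end{theorem}

Recall that the \emph{cogrowth rate} of $F_m/N$ is
$\limsup_k |N \cap S^k|^{1/k}$.

\begin{corollary}\label{Cfree}
For each $m \geq 2$, the spectral radii, cogrowth rates, entropies and
growth rates of the quotients of $F_m$ are exactly as listed in
Table~\ref{Tvalues}. Each value is attained by Cayley graphs of
arbitrarily large girth.
\end{corollary}

\begin{proof}
For the simple random walk on $F_m$ we have $\rho = \sqrt{2m-1}/m$,
$h = \frac{m-1}{m} \log(2m-1)$ and $e^v = 2m-1$. Theorem~\ref{Tmain} and
monotonicity give these three rows of the table. By \cite{Gri80}, if
$N \neq 1$, then the cogrowth rate $\gamma$ lies in
$(\sqrt{2m-1}, 2m-1]$ and satisfies $2m\rho = \gamma + (2m-1)/\gamma$.
This formula is a bijection onto $(\sqrt{2m-1}/m, 1]$.
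\end{proof}

Letting $m$ vary gives the two statements about real numbers made in the
abstract. Next, define the \emph{isoperimetric constant}
\[
\iota(G) := \inf_A \frac{1}{|A|} \sum_s \mu(s) \, |As \setminus A|,
\]
where $A$ runs over the non-empty finite subsets of $G$.

\begin{theorem}\label{Tiso}
Theorem~\ref{Tmain} also holds for $\beta = \iota$.
\end{theorem}

Theorem~\ref{Tmain} follows from an approximate version, the point of
which is that the quotient remains in $\cS$. This is why we need that
class even when $G$ is free.

\begin{proposition}\label{Pstep}
Let $G \in \cS$ be finitely generated, let $0 \leq \alpha < \beta(G)$ and
let $\epsilon > 0$. Then $G$ has a quotient $\oG \in \cS$ such that
$\alpha < \beta(\oG) < \alpha + \epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
If $\alpha = \beta(G)$, take $N = 1$. Otherwise, repeated use of
Proposition~\ref{Pstep} gives normal subgroups
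$N_1 \leq N_2 \leq \cdots$ such that $G/N_j \in \cS$ and
$\alpha < \beta(G/N_j) < \alpha + 1/j$. By Lemma~\ref{Llimit}, their
union $N$ satisfies $\beta(G/N) = \alpha$.

Since $G$ is residually finite, it has a normal subgroup $N'$ of finite
index which avoids the given finite set. The map
$G/(N \cap N') \to G/N$ has finite kernel, so (F1) and (F2) allow us to
replace $N$ by $N \cap N'$.
\end{proof}

The next three sections prove Proposition~\ref{Pstep}.

\section{Reduction to products of free groups}\label{Sreduce}

Throughout this section, $G \in \cS$ is finitely generated.

\begin{proposition}\label{Papprox}
Let $\theta$ be a symmetric, finitely supported probability measure on
$G$, and let $0 < c < 1$. Then $G$ has a quotient $\oG \in \cV$ such that
$c \, \rho(\oG, \theta) \leq \rho(G, \theta)$.
\end{proposition}

\begin{proof}
By (\ref{Eembed}), we may assume that $G \leq L \times (A \wr \Sigma_n)$,
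where $L \in \cV$ and $A$ is a right-angled Artin group. We use induction
on the number of generators of $A$. If there are none, then $G \in \cV$.

Otherwise, fix a generator $t$. Let $A'$ be generated by the others, and
let $C \leq A'$ be generated by those adjacent to $t$. A comparison of
presentations shows that
\[
A = \Free(A'/C) \rtimes A',
\]
where the coset $gC$ corresponds to $gtg^{-1}$. Let $\pi$ be the
projection from $G$ to $B := L \times (A' \wr \Sigma_n)$. By
Theorem~\ref{Tknown}(1), there is a $\sqrt{c}$-localizing set
$Y \subset B$.

The set $K(Y)$ lies in $\ker \pi \leq \Free(A'/C)^n$. It is a finite
union of images of fundamental groups of finite graphs, and each of these
is finitely generated. Hence $K(Y) \subset \Free(\Omega_0)^n$ for some
finite set $\Omega_0 \subset A'/C$. A retract of a residually finite
group is closed in the profinite topology. So there is a subgroup
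$C' \geq C$ of finite index in $A'$ such that $\Omega_0$ injects into
$A'/C'$.

Put $\overline{A} := \Free(A'/C') \rtimes A'$, and let $G'$ be the image
of $G$ in $L \times (\overline{A} \wr \Sigma_n)$. The kernel of
$G \to G'$ lies in $\ker \pi$ and meets $K(Y)$ trivially. Thus
Lemma~\ref{Llocal} gives $\sqrt{c} \, \rho(G',\theta) \leq \rho(G,\theta)$.

Finally, $\overline{A}$ embeds in $U \times A'$, where
$U := \Free(A'/C') \rtimes \mathrm{Sym}(A'/C')$ is finitely generated and
virtually free. Hence
\[
G' \leq \bigl( L \times (U \wr \Sigma_n) \bigr) \times (A' \wr \Sigma_n),
\]
and the induction hypothesis, with $\sqrt{c}$ in place of $c$, completes
the proof.
\end{proof}

Rapid decay transfers this conclusion to growth and entropy.

\begin{lemma}\label{Lgrowth}
Suppose $\alpha < v(G)$. For all large $q$, the uniform measure $\theta$
on $S^q$ satisfies $h(G,\theta) > q\alpha$. Any quotient $\oG$ with
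$h(\oG,\theta) > q\alpha$ has $v(\oG) > \alpha$.
\end{lemma}

\begin{proof}
By (F3) and Theorem~\ref{Tknown}(2),
$h(G,\theta) \geq \log |S^q| - O(\log q)$. For the second claim, note
that $\theta^{*k}$ is supported in $S^{qk}$, so
$h(\oG,\theta) \leq q \, v(\oG)$.
\end{proof}

\begin{proposition}\label{Papprox2}
If $0 \leq \alpha < \beta(G)$, then $G$ has a quotient $\oG \in \cV$ with
$\beta(\oG) > \alpha$.
\end{proposition}

\begin{proof}
For $\beta = \kappa$ this is Proposition~\ref{Papprox}. By
Lemma~\ref{Lgrowth}, the case $\beta = v$ follows from the case
$\beta = h$, applied to another measure.

So let $\alpha < \alpha' < h(G)$. Write
$\mu^{*q} = p\theta + (1-p)\theta'$, where $\theta$ is $\mu^{*q}$
conditioned on the symmetric set $\{ \mu^{*q} \leq e^{-q\alpha'} \}$, and
$p$ is the measure of that set. Then
$\|\theta\|_2^2 \leq e^{-q\alpha'}/p$, and $p \to 1$ by (F4).
Theorem~\ref{Tknown}(2) and Proposition~\ref{Papprox}, with $c = 1/2$,
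give a quotient $\oG \in \cV$ such that
\[
-2 \log \rho(\oG,\theta) \geq q\alpha' - O(\log q).
\]
On $\oG$, the measure $\mu^{*qk}$ is the average of convolutions of $k$
factors, each of which is independently $\theta$ with probability $p$ and
$\theta'$ otherwise. A convolution with $j$ factors $\theta$ has $\ell^2$
norm at most $\rho(\oG,\theta)^j$. By (F3) and the concavity of entropy,
$\Ent(\mu^{*qk}) \geq -2pk \log \rho(\oG,\theta)$. Hence
$h(\oG) \geq p\alpha' - O(q^{-1} \log q)$, which exceeds $\alpha$ for
large $q$.
\end{proof}

It is now possible to isolate a single free group.

\begin{definition}\label{Dstandard}
Suppose $G \leq L \times (F \wr \Sigma_n)$, where $L \in \cV$ and $F$ is
free of finite rank. For a homomorphism $\phi : F \to W$, let $G_\phi$ be
the image of $G$ in $L \times (W \wr \Sigma_n)$. We say that $G$ is in
\emph{standard form} for $\alpha$ if
\begin{enumerate}
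\item $F$ has rank at least two;
\item some subgroup of finite index in $G$ lies in $L \times F^n$ and
projects onto each of the $n$ copies of $F$;
\item $\beta(G_\triv) \leq \alpha < \beta(G)$, where $\triv$ is the
trivial homomorphism.
\end{enumerate}
\end{definition}

Note that $G_\phi \in \cS$ whenever $W \in \cS$.

\begin{corollary}\label{Cstandard}
If $0 \leq \alpha < \beta(G)$, then $G$ has a quotient in standard form
for $\alpha$.
\end{corollary}

\begin{proof}
By Proposition~\ref{Papprox2}, we may assume that $G \in \cV$. Then a
normal subgroup $G_0$ of some finite index $n$ embeds in a product of
free groups $F^{(1)} \times \cdots \times F^{(k)}$. Replacing each factor
by the image of $G_0$, we may assume that $G_0$ projects onto each of
them. By (\ref{Eembed}), $G$ embeds in
$\prod_j (F^{(j)} \wr \Sigma_n)$, and condition~(2) holds for every
factor.

Let $G^{(j)}$ be the image of $G$ in the product of the first $j$
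factors, and take the least $j$ with $\beta(G^{(j)}) > \alpha$. Then
$j \geq 1$. If $F^{(j)}$ were cyclic, then $F^{(j)} \wr \Sigma_n$ would
be virtually abelian, and (F1) or (F2) would give
$\beta(G^{(j)}) = \beta(G^{(j-1)})$. So (1) holds for $G^{(j)}$, with
$F = F^{(j)}$. Condition~(3) holds because
$G^{(j)}_\triv \to G^{(j-1)}$ has finite kernel.
\end{proof}

In the next two sections, $G$ is in standard form for $\alpha$, and $\cA$
is a basis of $F$. Given a homomorphism $w \mapsto \bar{w}$ from $F$ to a
group $B$, the \emph{Cayley graph} of $B$ has edge set $B \times \cA$,
where the edge $(b,a)$ runs from $b$ to $b\bar{a}$. It need not be
connected.

\section{Quotients with prescribed spectral radius}\label{Sradius}

We record a word by the edges it crosses in a finite Cayley graph, and
allow more and more pairs of edges to commute. Making nearby edges
commute loses no information. Each further orbit of commutation relations
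can be hidden by Lemma~\ref{Llocal}.

\begin{proof}[Proof of Proposition~\ref{Pstep} for $\beta = \kappa$]
Let $r \geq 1$ bound the word lengths of the coordinates in $F$ of the
elements of $S$. Let $u$ be the size of the ball of radius $r$ in $F$.
Choose $\tau \in (0,1)$ close to $1$, and then an integer $R > 2r$, so
that
\begin{equation}\label{Echoice}
\tau^r - 2\delta > e^{-\epsilon/n},
\qquad \text{where } \delta := (2u^2 \tau^{R-2r})^{1/2}.
\end{equation}

\noindent\textbf{Step 1.} \emph{The kernel.}
Let $B_0$ be a finite quotient of $F$ in which no non-trivial word of
length at most $R+3$ vanishes. Let $E_0$ be the edge set of its Cayley
graph, and put $B := \Ztwo^{E_0} \rtimes B_0$. Map $F$ to $B$ by sending
a word to the sum modulo $2$ of the edges along its path from $1$,
together with the endpoint of that path.

For $b = (z,\gamma) \in B$, let $\wt(b)$ be the number of non-zero
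entries of $z$. This function is subadditive and invariant under
inversion. Moreover, $\wt(\bar{w}) \leq |w|$ for all $w \in F$, and
\begin{equation}\label{Eweight}
\wt(\bar{w}) = |w| \qquad \text{whenever } |w| \leq R+3.
\end{equation}
Choose $p \in (0,1)$ with $2\sqrt{p(1-p)} = \tau$, and set
\[
\xi(b)^2 := |B_0|^{-1} p^{\wt(b)} (1-p)^{|E_0| - \wt(b)},
\qquad \xi > 0.
\]
Thus $\xi^2$ is the product of two-point measures with the uniform
measure on $B_0$. Right multiplication by $g$ changes exactly $\wt(g)$
entries of $z$, at positions which depend only on $\gamma$. Hence
\begin{equation}\label{Ekernel}
\sum_{b \in B} \xi(b) \xi(bg) = \tau^{\wt(g)}
\qquad \text{for all } g \in B.
\end{equation}

\noindent\textbf{Step 2.} \emph{A chain of quotients.}
Let $D \subset B$ be a symmetric set containing
$D_0 := \{ b : \wt(b) \leq R \}$. Let $A_D$ be the right-angled Artin
group with a generator $x_{b,a}$ for each edge $(b,a)$ of the Cayley
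graph of $B$, where distinct generators $x_{b,a}$ and $x_{b',a'}$ are
adjacent if and only if $b^{-1}b' \in D$. The group $B$ acts on $A_D$ by
left translation of the edges. Define
\[
\phi_D : F \to A_D \rtimes B, \qquad a \mapsto x_{1,a} \, \bar{a}
\qquad (a \in \cA).
\]
The component of $\phi_D(w)$ in $A_D$ is the word formed by the edges
along the path of $w$ from $1$. Write $G_D$ for $G_{\phi_D}$. Then
$G_D \in \cS$, and $G_{D'}$ is a quotient of $G_D$ if $D \subset D'$.

We claim that
\begin{equation}\label{Eends}
\kappa(G_B) \leq \alpha < \kappa(G_{D_0}).
\end{equation}
The group $A_B \rtimes B$ is virtually abelian, so
$\kappa(G_B) = \kappa(G_\triv) \leq \alpha$ by (F1).

For the second inequality, it suffices to show that $\phi_{D_0}$ is
injective. Suppose a non-empty reduced word lies in its kernel. Then its
path crosses some edge $(b,a)$, follows a closed path, and crosses
$(b,a)$ in the opposite direction, with $b^{-1}b' \in D_0$ for every edge
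$(b',a')$ of the closed path. That closed path is non-empty and reduced,
so it has more than $R+3$ edges. If $(b',a')$ is the edge in position
$R+2$, then $b$ and $b'$ are joined by a reduced path of length between
$R+1$ and $R+3$. By (\ref{Eweight}), $\wt(b^{-1}b') > R$, a
contradiction.

\noindent\textbf{Step 3.} \emph{Hiding one orbit of relations.}
Fix $g \in B \setminus D_0$. Let $U \subset B$ be the image of the ball
of radius $r$ in $F$, and put $Z := UgU \cup Ug^{-1}U$. This set is
symmetric and has at most $2u^2$ elements, each of weight greater than
$R - 2r$. Define
\[
\xi'(b) := \max \Bigl\{ 0, \ \xi(b) - \sum_{z \in Z} \xi(bz) \Bigr\}
\qquad \text{and} \qquad Y := \supp \xi'.
\]
If $b \in Y$ and $z \in Z$, then $\xi(b) > \xi(bz)$. Since $Z$ is
symmetric, it follows that $bz \notin Y$. Consequently,
\begin{equation}\label{Ehide}
b^{-1}b' \notin \{ g, g^{-1} \} \qquad \text{for all } b, b' \in YU.
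\end{equation}
Next, $\xi(b) - \xi'(b)$ is the smaller of $\xi(b)$ and
$\sum_z \xi(bz)$, so its square is at most their product. By
(\ref{Ekernel}), $\|\xi - \xi'\| \leq \delta$. As
$0 < \|\xi'\| \leq 1$, the unit vector $\eta := \xi'/\|\xi'\|$ satisfies
\begin{equation}\label{Eeta}
\sum_b \eta(b) \eta(bb') \geq \tau^r - 2\delta
\qquad \text{for all } b' \in U.
\end{equation}

\noindent\textbf{Step 4.} \emph{Each step is small.}
Let $D' := D \cup \{ g, g^{-1} \}$, and let $\pi : G \to B \wr \Sigma_n$
be the natural map. Put
\[
Y^* := Y^n \times \Sigma_n
\qquad \text{and} \qquad
\Xi(y;\sigma) := (n!)^{-1/2} \eta(y_1) \cdots \eta(y_n).
\]
By (\ref{Eeta}), the right translates of $\Xi$ show that $Y^*$ is
$c$-localizing, where $c := (\tau^r - 2\delta)^n > e^{-\epsilon}$.

Suppose $k \in K(Y^*)$ vanishes in $G_{D'}$. Each coordinate $w$ of $k$
is represented by a word which labels a closed path in the Cayley graph
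of $B$, based at some $y \in Y$ and with all its vertices in $YU$. Thus
$y \phi_D(w) y^{-1}$ lies in the subgroup of $A_D$ generated by the
$x_{b,a}$ with $b \in YU$. By (\ref{Ehide}), the sets $D$ and $D'$ induce
the same graph on these generators, so this subgroup injects into
$A_{D'}$. Hence $\phi_D(w) = 1$, and $k$ vanishes in $G_D$.
Lemma~\ref{Llocal} now gives
\[
\kappa(G_D) < \kappa(G_{D'}) + \epsilon.
\]

Pass from $D_0$ to $B$ by adding one pair $\{g, g^{-1}\}$ at a time. By
(\ref{Eends}), there is a last set $D$ in this chain with
$\kappa(G_D) > \alpha$, and it is not $B$. Then
$\kappa(G_D) < \alpha + \epsilon$, as required.
\end{proof}

\section{Quotients with prescribed entropy or growth}\label{Sgrowth}

An amenable kernel can change entropy and growth, so a different chain is
needed here. We store the edges of a path on a set of lamps, of which
every word visits very few, and then reduce the capacity of the lamps one
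bit at a time.

Let $\Delta := \Ztwo * V$, where $V$ is the Klein four-group. Suppose $F$
acts on a set with base point $o$. The \emph{inverted orbit} of a word
$w$, not necessarily reduced, is
\[
O(w) := \{ xo : x \text{ is a prefix of } w \}.
\]
Lemma~\ref{Lorbit} provides, for each $\delta > 0$, an integer $d$, a
homomorphism $F \to P := \Delta \wr \Sigma_d$ and a point
$o \in \Omega := [d] \times \Delta/V$ with the following properties.
\begin{enumerate}
\item[(P1)] There is a constant $C$ such that, for every $\ell$, there
are at most $Ce^{\delta\ell}$ pairs consisting of the image in $P$ of a
word $w$ of length at most $\ell$ and a subset of $O(w)$.

\item[(P2)] No subgroup of finite index in $F$ has almost invariant
vectors in $\ell^2(\Omega)$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{Pstep} for $\beta = h$ and
$\beta = v$]
If $\beta = h$, let $\theta := \mu$ and $q := 1$. If $\beta = v$, take
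$\theta$ and $q$ from Lemma~\ref{Lgrowth}. In both cases
$h(G,\theta) > q\alpha$, and every quotient with this property has
$\beta > \alpha$. Let $r \geq 1$ bound the lengths of the coordinates of
the elements of $S \cup \supp \theta$. Choose $\delta > 0$ such that
\begin{equation}\label{Edelta}
2nr\delta < \epsilon
\qquad \text{and} \qquad
nr\delta < h(G,\theta) - q\alpha,
\end{equation}
and take $P$, $\Omega$ and $o$ as above.

\noindent\textbf{Step 1.} \emph{A chain of quotients.}
Let $\ell$ be a large integer, to be fixed in Step~3. Free groups are
residually finite $2$-groups, so $F$ has a quotient $Q$ which is a finite
$2$-group and in which no non-trivial word of length at most $2r\ell$
vanishes. Let $E$ be the edge set of the Cayley graph of $Q$, and let
$M_0 := \Ztwo^E$. Every non-zero finite $Q$-module over $\Ztwo$ has a
non-zero fixed vector. Hence there are surjections of $Q$-modules
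\[
M_0 \to M_1 \to \cdots \to M_{|E|} = 0,
\]
each with kernel of order two. Put
$W_j := M_j^{(\Omega)} \rtimes (P \times Q)$, where $P$ permutes the
lamps $\Omega$ and $Q$ acts on their values.

Define $\phi_0 : F \to W_0$ as follows. The element $\phi_0(a)$, for
$a \in \cA$, has the natural image in $P \times Q$, and its only non-zero
lamp is $o$, with value the edge $(1,a)$. Thus, when the path of a word
crosses the edge $(x,a)$ of the Cayley tree of $F$, the image of this
edge in $E$ is added to the lamp $xo$. We say that the edge is
\emph{written} at $xo$. In particular, the lamp configuration of
$\phi_0(w)$ is supported in $O(w)$. Let $\phi_j : F \to W_j$ be the
induced maps, and write $G_j$ for $G_{\phi_j}$.

\noindent\textbf{Step 2.} \emph{Each step is small.}
Consider two elements of $S^k$ in $G_j$ with the same image in $G_{j+1}$.
They differ by an element whose components in $L$ and $\Sigma_n$ are
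trivial. Each of its $n$ coordinates has the form $\phi_j(w)$, with
$|w| \leq 2rk$, and is a lamp configuration with values in a group of
order two. Such a configuration is determined by its support, which is a
subset of $O(w)$. By (P1), each fibre meets $S^k$ in at most
$(Ce^{2r\delta k})^n$ points.

For the final map $G_{|E|} \to G_\triv$, property (P1) gives the same
bound with an extra factor $|Q|^n$. By (F2) and (\ref{Edelta}), each map
in the chain
\begin{equation}\label{Echain}
G_0 \to G_1 \to \cdots \to G_{|E|} \to G_\triv
\end{equation}
lowers $\beta$ by less than $\epsilon$.

\noindent\textbf{Step 3.} \emph{The chain starts above $\alpha$.}
We show that
\begin{equation}\label{Edecode}
h(G,\theta) \leq h(G_0,\theta) + nr\delta + C'/\ell,
\end{equation}
where $C'$ is independent of $\ell$ and $Q$. By (\ref{Edelta}), we may
then fix $\ell$ so that $h(G_0,\theta) > q\alpha$, whence
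$\beta(G_0) > \alpha$.

Let $(X_t)$ be the random walk on $G$ with increments of law $\theta$.
Reading the coordinates of each increment as reduced words, we obtain $n$
paths in the Cayley tree of $F$. Their edges are written at lamps in
$[n] \times \Omega$, the first entry being the number of the path. The
lamps written at time $t$ lie in $X_{t-1}J$, where
\[
J := [n] \times \{ xo : x \in F, \ |x| \leq r \}.
\]

By (P2) and Definition~\ref{Dstandard}(2), no subgroup of finite index in
$G$ has almost invariant vectors in $\ell^2([n] \times \Omega)$. The
support of $\theta * \theta$ generates a subgroup of index at most two.
So $\theta$ acts on this Hilbert space with norm $\gamma < 1$, and
\[
\mathbb{P}( X_t J \cap X_{t'} J \neq \emptyset ) \leq |J| \gamma^{|t-t'|}.
\]
Divide the times $1, \ldots, k\ell$ into $k$ consecutive blocks of length
$\ell$. Call a time \emph{bad} if some lamp written at that time is also
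written during another block. The number $\nu_j$ of bad times in block
$j$ satisfies
\begin{equation}\label{Ebad}
\mathbb{E} \, \nu_j \leq 2|J| \sum_{i \geq 1} i \gamma^i.
\end{equation}
This bound is independent of $k$, $\ell$ and $Q$. It implies a similar
bound for the entropy of the non-negative integer $\nu_j$.

We now recover $X_{k\ell}$ from its image $\overline{X}$ in $G_0$ and a
little extra information. Let $U_j$ be the set of lamps written during
block $j$. For each $j$, reveal
\begin{itemize}
\item the image of $X_{(j-1)\ell}^{-1} X_{j\ell}$ in $P \wr \Sigma_n$,
\item the set $X_{(j-1)\ell}^{-1} U_j$, and
\item the number $\nu_j$.
\end{itemize}
By (P1), the first two items together take at most
$n! \, (Ce^{r\delta\ell})^n$ values. So the revealed data have entropy at
most $nr\delta\ell + O(1)$ per block. They determine all the sets $U_j$,
because $G$ acts on the lamps through $P \wr \Sigma_n$.

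For $i \in [n]$, let $c_{j,i} \in \Ztwo^E$ be the sum of the values of
$\overline{X}$ at those lamps $(i,\omega)$ which lie in $U_j$ and in no
other $U_{j'}$. Let $x$ and $y$ be the $i$th coordinates of
$X_{(j-1)\ell}$ and $X_{j\ell}$. Modulo $2$, the edges crossed by the
$i$th path during block $j$ sum to the geodesic $[x,y]$. Those omitted
from $c_{j,i}$ were written at bad times. Therefore $c_{j,i}$ differs
from the image of $[x,y]$ in at most $r\nu_j$ entries.

Suppose $x$ is known. Let $y'$ be any other point within distance $r\ell$
of $x$ such that the image of $[x,y']$ has the same property. Then the
image of $[y,y']$ in $\Ztwo^E$ has at most $2r\nu_j$ non-zero entries.
This geodesic has length at most $2r\ell$, so it embeds in the Cayley
graph of $Q$, and its length is therefore at most $2r\nu_j$. Hence there
are at most $(2|\cA|+1)^{2r\nu_j}$ possibilities for $y$.

Treating the blocks in order and using (\ref{Ebad}), we determine all the
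coordinates at a further cost of $O(1)$ in conditional entropy per block.
The components of $X_{k\ell}$ in $L$ and $\Sigma_n$ are part of
$\overline{X}$. Thus
\[
\Ent(X_{k\ell}) \leq \Ent(\overline{X}) + k (nr\delta\ell + C').
\]
Dividing by $k\ell$ and letting $k \to \infty$ gives (\ref{Edecode}).

\noindent\textbf{Step 4.} \emph{Returning to the class $\cS$.}
The chain (\ref{Echain}) starts with $\beta > \alpha$ and ends with
$\beta \leq \alpha$. By Step~2, some $j$ satisfies
$\alpha < \beta(G_j) < \alpha + \epsilon$. Embedding $Q$ diagonally, we
have
\[
W_j \leq \Lambda \wr \Sigma_d,
\qquad \text{where }
\Lambda := M_j^{(\Delta/V)} \rtimes (\Delta \times Q).
\]
The map $\Lambda \to \Delta$ has locally finite kernel. By
Lemma~\ref{Ldirect}, $\Lambda$ is the direct limit of a sequence of
finitely generated virtually free groups $\Lambda_i$. Then
$\Lambda \wr \Sigma_d$ is the direct limit of the groups
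$\Lambda_i \wr \Sigma_d \in \cV$.

Since $F$ is free of finite rank, $\phi_j$ lifts to compatible
homomorphisms $\psi_i : F \to \Lambda_i \wr \Sigma_d$ for all large $i$.
Their kernels increase to $\ker \phi_j$, so the kernels of
$G \to G_{\psi_i}$ increase to that of $G \to G_j$. By
Lemma~\ref{Llimit}, $\beta(G_{\psi_i}) \to \beta(G_j)$. Hence
$\oG := G_{\psi_i}$ is as required for large $i$.
\end{proof}

This completes the proof of Theorem~\ref{Tmain}.

\section{Isoperimetric constants}\label{Siso}

By the co-area formula, $\iota(G)$ is the infimum of
\[
I(f) := \frac{1}{2\|f\|_1} \sum_{x,s} \mu(s) \, |f(x) - f(xs)|
\]
over the non-zero, finitely supported functions $f \geq 0$. This allows
us to repeat the argument for the spectral radius in $\ell^1$.

\begin{proof}[Proof of Theorem~\ref{Tiso}]
Besides its vanishing for the trivial group, the proof of
Theorem~\ref{Tmain} used three properties of $\kappa$:
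Lemma~\ref{Llimit}, fact (F1) and Lemma~\ref{Llocal}. We verify their
analogues for $\iota$.

Pushing $f$ forward to a quotient does not increase $I(f)$. If
$N = \bigcup_j N_j$ is an increasing union, then any finite subset of
$G/N$ lifts to $G/N_j$, together with all its internal edges, for large
$j$. This gives the analogue of Lemma~\ref{Llimit}.

Next, suppose $N$ is amenable and $\sigma : G/N \to G$ is a section.
Given $f$ on $G/N$ and a finite set $\Phi \subset N$, put
$\widetilde{f}(k\sigma(x)) := 1_\Phi(k) f(x)$ for $k \in N$. Then
$I(\widetilde{f}) \to I(f)$ as $\Phi$ runs through a right F{\o}lner
sequence. This gives the analogue of (F1).

Finally, under the hypotheses of Lemma~\ref{Llocal}, with $\theta = \mu$
and $0 < c < 1$, we claim that
\begin{equation}\label{Eiso}
\iota(G/N_1) \leq \iota(G/N_2) + \sqrt{1-c^2}.
\end{equation}
Given $f$ on $G/N_2$, put $f_b(x) := \xi_{\pi(x)}(b)^2 f(x)$, so that
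$\sum_b \|f_b\|_1 = \|f\|_1$. By the Cauchy--Schwarz inequality,
$\| \xi_{\pi(x)}^2 - \xi_{\pi(xs)}^2 \|_1 \leq 2\sqrt{1-c^2}$. Hence
\[
\sum_b |f_b(x) - f_b(xs)| \leq |f(x) - f(xs)| + 2\sqrt{1-c^2} \, f(x),
\]
and some non-zero $f_b$ has $I(f_b) \leq I(f) + \sqrt{1-c^2}$. Every
closed path in the support of $f_b$ has its label in
$K(Y) \cap N_2 \subset N_1$. So this support lifts to $G/N_1$ with all
its internal edges, which proves (\ref{Eiso}).

Lemma~\ref{Llocal} was applied in Proposition~\ref{Papprox} and in
Section~\ref{Sradius}, and in both places $c$ may be taken arbitrarily
close to $1$. The same constructions therefore prove the theorem.
\end{proof}

\appendix

\section{Two lemmas on the group $\Ztwo * V$}

Write $\Delta = \langle \mathsf{a} \rangle * V$, where
$V = \{ 1, \mathsf{b}, \mathsf{c}, \mathsf{d} \}$. The first lemma is a
finite-level version of the estimates in \cite{BE}. The use of weights is
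due to Bartholdi \cite{Bartholdi}.

\begin{lemma}\label{Lorbit}
Let $F$ be free of finite rank at least two, and let $\delta > 0$. There
are an integer $d$, a homomorphism $F \to \Delta \wr \Sigma_d$ and a
point $o \in [d] \times \Delta/V$ which satisfy \textup{(P1)} and
\textup{(P2)}.
\end{lemma}

\begin{proof}
The retraction $\Delta \to V$ with $\mathsf{a} \mapsto \mathsf{b}$ has a
torsion-free kernel of index $4$. Since $\Delta$ has Euler characteristic
$-1/4$, this kernel is free of rank two. So we may fix a homomorphism
$F \to \Delta$ whose image has finite index.

Grigorchuk's recursion is the homomorphism
$\chi : \Delta \to \Delta \wr \Sigma_2$ which sends $\mathsf{a}$ to the
transposition and is given on $V$ by
\[
\mathsf{b} \mapsto (\mathsf{a}, \mathsf{c}), \qquad
\mathsf{c} \mapsto (\mathsf{a}, \mathsf{d}), \qquad
\mathsf{d} \mapsto (1, \mathsf{b}).
\]
Iterating it $k$ times gives $\Delta \to \Delta \wr \Sigma_d$, with
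$d = 2^k$, and hence an action of $\Delta$ on
$\Omega_k := [2]^k \times \Delta/V$. The point
$o_k := (2, \ldots, 2, V)$ is fixed by $V$. We show that the composite
map from $F$ has the required properties when $k$ is large.

The elements of $\Delta$ whose image under $\chi$ has trivial permutation
form a subgroup of index two, which projects onto $\Delta$ in each
coordinate. By induction, every subgroup of finite index in $F$ contains
another which preserves each copy of $\Delta/V$ in $\Omega_k$, and acts
on it through a subgroup of finite index in $\Delta$. Such subgroups are
non-amenable, and $\ell^2(\Delta/V)$ is contained in $\ell^2(\Delta)$.
This proves (P2).

For (P1), write a word in $\mathsf{a}$ and $V$ as
$w = v_0 \mathsf{a} v_1 \cdots \mathsf{a} v_j$, with \emph{syllables}
$v_i \in V$. To do so, multiply adjacent letters from $V$ and insert
trivial syllables where necessary, but never cancel the letters
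$\mathsf{a}$. As $V$ fixes $o_k$, this does not change the inverted
orbit, which has at most $j+1$ points. Give $1$, $\mathsf{d}$,
$\mathsf{c}$ and $\mathsf{b}$ the weights $0$, $1$, $2$ and $3$,
respectively. These weights are subadditive on $V$. Put
$\|w\| := \sum_i (3 + |v_i|)$, where $|v_i|$ is the weight of $v_i$.

Applying $\chi$ letter by letter produces two coordinate words $w_1$ and
$w_2$. The syllables $\mathsf{b}$, $\mathsf{c}$, $\mathsf{d}$ and $1$
contribute $6$, $5$, $4$ and $3$ to $\|w\|$. Counting $3$ for each letter
$\mathsf{a}$, their images have total weight $5$, $4$, $3$ and $0$.
Hence
\[
\|w_1\| + \|w_2\| \leq \tfrac{5}{6} \|w\| + 6.
\]
The coordinates of a prefix of $w$ are prefixes of $w_1$ and $w_2$,
before adjacent letters are multiplied. Therefore
\[
O(w) \subset (\{1\} \times O(w_1)) \cup (\{2\} \times O(w_2)),
\]
where the orbit on the left is taken in $\Omega_k$ and those on the right
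in $\Omega_{k-1}$.

A word of length at most $\ell$ in $F$ becomes a word in $\Delta$ with
$\|w\| \leq C_1(\ell+1)$, where $C_1$ is independent of $k$, and its
inverted orbit can only grow. After $k$ iterations, we obtain a list of
$d$ words whose weights sum to at most
\[
t := (5/6)^k C_1 (\ell+1) + 6d.
\]
The list has at most $t/3$ syllables. It is specified by these syllables,
together with marks on those which end a word, so there are at most
$2 \cdot 8^{t/3}$ such lists. The list and one of $d!$ permutations
determine the image of $w$. The list also determines a set of at most
$t/3$ points containing $O(w)$. So the number of pairs in (P1) is at most
$2 \, d! \, 16^{t/3}$. It remains to choose $k$ so that
$(5/6)^k C_1 \log 16 < 3\delta$.
\end{proof}

\begin{lemma}\label{Ldirect}
If a countable group $\Lambda$ maps onto $\Delta$ with locally finite
kernel, then $\Lambda$ is the direct limit of a sequence of finitely
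generated virtually free groups.
\end{lemma}

\begin{proof}
Let $\Lambda'$ and $\Lambda''$ be the preimages of
$\langle \mathsf{a} \rangle$ and $V$. The action of $\Lambda$ on the
Bass--Serre tree of $\Delta$ shows that $\Lambda$ is the amalgam of
$\Lambda'$ and $\Lambda''$ over their intersection. Both groups are
countable and locally finite, so they are increasing unions of finite
subgroups $\Lambda'_i$ and $\Lambda''_i$. The amalgam $\Lambda_i$ of
$\Lambda'_i$ and $\Lambda''_i$ over their intersection is finitely
generated and virtually free. Amalgams commute with direct limits, so
$\Lambda = \varinjlim \Lambda_i$.
\end{proof}

\end{document}
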